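\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PIP}{\mathrm{PIP}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}

\begin{document}
\title{The piecewise integral projective group of the $3$-sphere is finitely generated}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Thurston's group $\PIP(S^n)$ is the $n$-dimensional analogue of the Ptolemy-Thompson group $T$. We prove that $\PIP^+(S^3)$ is a simple group generated by $SL_4(\Z)$ and one shear. For every $n\geq4$ the corresponding elements do not generate, and $\PIP(S^n)$ is finitely generated if and only if the smooth mapping class group of $S^4$ is. This mapping class group is the quotient of $\PIP^+(S^4)$ by the subgroup generated by shears.

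\medskip\noindent 2020 MSC Classification: 20F05, 20E32, 57Q15, 57R50, 52B20

\noindent Keywords: Thompson group, piecewise integral projective map, flip, pseudo-isotopy.
\end{abstract}

\section*{Introduction}

Consider the homeomorphisms of $\R^{n+1}$ which are given by matrices of $GL_{n+1}(\Z)$ on the cones of some rational fan. They act faithfully on the sphere of rays and form the \emph{piecewise integral projective group} $\PIP(S^n)$. Maps of this kind were introduced by Thurston, who recognized the orientation-preserving subgroup $\PIP^+(S^1)$ as Thompson's group $T$ (see \cite[\S7]{CFP}). The higher groups are much larger. For instance, the mapping class group of a closed surface of genus $g\geq3$ embeds in $\PIP(S^{6g-7})$ through its action on measured foliations (\cite{Th}). The question whether they are finitely generated is usually attributed to Thurston, and we know of no published answer beyond the circle. This paper is about the dimensions $n\geq3$, where the question turns out to involve differential topology.

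Let $E_{n+1}$ be the subgroup generated by $SL_{n+1}(\Z)$ and the shear
\[\mu(x_1,x_2,x_3,\dots)=(x_1,\;x_2+\max(0,x_1),\;x_3,\dots).\]
It is known that $T=E_2$ (\cite{Us}). Our first result extends this.

\begin{theorem}\label{A}
We have $\PIP^+(S^n)=E_{n+1}$ for $n\leq3$. In particular $\PIP(S^3)$ is finitely generated.
\end{theorem}

Three is the last such dimension. Let $\Pi=\pi_0\Diff^+(S^4)$ be the smooth mapping class group of the $4$-sphere. It is abelian, and Kang, Park and Taniguchi have shown in the recent preprint \cite[Theorem 1.1]{KPT} that it is nontrivial. We use their result only for the two assertions marked $(\dagger)$.

\begin{theorem}\label{B}
There is an exact sequence
\[1\to E_5\to\PIP^+(S^4)\to\Pi\to1.\]
For each $n\geq4$, the group $\PIP(S^n)$ is finitely generated if and only if $\Pi$ is finitely generated. Moreover $\PIP^+(S^n)\neq E_{n+1}$ for all $n\geq 4$ $(\dagger)$.
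\end{theorem}

Thus all the cases $n\geq4$ of Thurston's question are equivalent to each other, and to a single problem about smooth $4$-manifolds. To our knowledge that problem is open, and we do not solve it. The question of simplicity, on the other hand, is answered in every dimension.

\begin{theorem}\label{C}
The group $\PIP^+(S^n)$ is simple for $n\neq4,5$. For $n=4,5$ its abelianization is $\Pi$, so that it is not simple $(\dagger)$.
\end{theorem}

Our use of flips parallels the finite presentation of the braided Ptolemy-Thompson groups by Funar and Kapoudjian (\cite{FK}). They work with a simply connected complex of elementary moves between decompositions of a surface. A cycle of the Ptolemy groupoid need not close up once it is lifted: the pentagon leaves a braid behind. Their main step is to factor the troublesome moves, and so to cut the unwanted $2$-cells into a few standard ones. Here the decompositions are simplicial fans with arbitrary real rays. Every flip lifts to a canonical integral map, and the higher pentagons again fail to close. We cut them into cells of one standard kind, whose defect is a product of shears. The complex itself is a version of the secondary fan of Gelfand, Kapranov and Zelevinsky (\cite{GKZ}).

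This shows that the integral group has the same abelianization as its real analogue, in which maps can be deformed. We compute the latter by smoothing one stratum at a time, in the manner of Munkres (\cite{Mu}), and applying theorems of Cerf and Hatcher. The relation between linear isotopies and smoothings goes back to Cairns and Kuiper (\cite{Ku}). Perfectness of real piecewise linear groups was studied by Epstein (\cite{Ep}) and, for surfaces, by Nariman (\cite{Na}). A separate and elementary argument shows that the abelianization is the only obstacle to passing from one dimension to the next.

\section{Piecewise integral projective groups}

\subsection{Fans and shears}

Put $d=n+1\geq2$. A map is \emph{homogeneous} if it commutes with positive scalars. A \emph{fan} is a finite complete fan of pointed polyhedral cones in $\R^d$. It is \emph{unimodular} if each maximal cone is spanned by a basis of $\Z^d$. It is \emph{regular} if its maximal cones are the domains of linearity of a convex function, which is then called strictly convex on the fan. The fan of coordinate orthants is $K_0$. Stars are closed. If $a$ is the chosen generator of a ray of a simplicial fan, its \emph{hat function} $h_a$ is linear on each cone, equals $1$ at $a$, and vanishes on the other rays. The \emph{blow-up} of a cone of a unimodular fan is the stellar subdivision at the sum of its primitive generators. We need three known facts.

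\begin{itemize}
\item[(F1)] Stellar subdivisions preserve regularity. They can be used to make any fan simplicial, and any rational fan unimodular (\cite{Ew}).
\item[(F2)] Every rational fan is refined by a fan obtained from $K_0$ by blow-ups of $2$-dimensional cones (\cite{DP}).
\item[(F3)] Any two regular unimodular fans are connected, through regular unimodular fans, by blow-ups and their inverses. This is toric weak factorization (\cite{Mo,Wl}). For regularity, apply \cite[Theorem 0.3.1]{AKMW} equivariantly.
\end{itemize}

\begin{definition}
Let $G_d$ be the group of orientation-preserving homeomorphisms of $\R^d$ which are linear on the cones of some fan, and let $P_d=\PIP^+(S^{d-1})\subset G_d$. A shear is an element of $G_d$ which reads $(y,t)\mapsto(y,t+\phi(y))$, with $t\in\R$, in some basis. It is integral if this is a basis of $\Z^d$ and the linear pieces of $\phi$ have integer coefficients.
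\end{definition}

The group $P_2=T$ is simple and equals $E_2$. Its subgroup supported in a rational sector is a copy of Thompson's group $F$, and is transitive on the rational rays inside the sector (\cite{CFP,Us}). We write $H_1$ for abelianization, and $[f]$ for the class of $f$.

\begin{lemma}\label{star}
Let $\sigma$ be a cone of a simplicial fan, with generators $a_1,\dots,a_j$, where $0<j<d$. Some product $\kappa$ of shears maps $\St(\sigma)$ onto $\R_{\geq0}^j\times\R^{d-j}$, and satisfies $\kappa(x+ta_i)=\kappa(x)+te_i$ everywhere and $x_i\circ\kappa=h_{a_i}$ on $\St(\sigma)$. If the fan is unimodular, the shears can be taken integral.
\end{lemma}

\begin{proof}
Elementary matrices are shears, so we may assume that $a_i=e_i$. In coordinates $(z,w)\in\R^j\times\R^{d-j}$ the link of $\sigma$ is the graph $z=\phi(w)$ of a piecewise linear map, which is integral in the unimodular case. Take $\kappa(z,w)=(z-\phi(w),w)$.
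\end{proof}

\begin{lemma}\label{E}
The group $E_d$ contains all integral shears. It is generated by conjugates of $T\times\id$, and hence is perfect.
\end{lemma}

\begin{proof}
We use induction, starting from $E_2=P_2$. An integral function $\phi$ on $\R^{d-1}$ is an integer combination of the hat functions of a unimodular fan. By Lemma \ref{star}, each of these has the form $\max(0,y_1)\circ\kappa$ with $\kappa\in E_{d-1}$. The associated shear is therefore conjugate to $\mu$ by an element of $E_d$. The second assertion holds because $SL_d(\Z)$ is generated by conjugates of $SL_2(\Z)$.
\end{proof}

\subsection{The commutator subgroup of $P_d$}

In this subsection $d\geq3$.

\begin{proposition}\label{normal}
Every nontrivial normal subgroup $N$ of $P_d$ contains $[P_d,P_d]$.
\end{proposition}

\begin{proof}
We use the double commutator trick of Higman and Epstein. Choose $f\in N$ and an open cone $U$ disjoint from $fU$. If $a,b$ are supported in $U$, then $[a,b]=[[a,f],b]\in N$. Now $U\cup\{0\}$ contains the star of a ray of some unimodular fan. By Lemma \ref{star}, $N$ contains all commutators of elements supported in $\{x_1\geq0\}$. So $N$ meets the simple group $T\times\id$ nontrivially, and $E_d\subset N$.

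Any element of $P_d$ becomes the identity on an open cone after multiplication by a matrix. After conjugation by an element of $E_d$, it is then supported in whichever of the half-spaces $\{\pm x_1\geq0\}$ we wish. Hence $P_d/N$ is abelian.
\end{proof}

\begin{proposition}\label{lower}
The subgroup $Q_d$ generated by $SL_d(\Z)$ and $P_{d-1}\times\id$ contains $[P_d,P_d]$.
\end{proposition}

\begin{proof}
Note that $E_d\subset Q_d$. For a unimodular fan $K$, let $\Lambda_K$ be generated by the elements of $Q_d$ which are supported in the star of some ray of $K$.

Let $K'$ be the blow-up of the cone spanned by $a$ and $b$, with new ray $v=a+b$. We claim that $\Lambda_K\subset\Lambda_{K'}$. Only the stars of $a$ and $b$ change. By symmetry it is enough to find $c\in\Lambda_{K'}$ with $c(\St_K(a))=\St_{K'}(a)$.

Use the coordinates $(z_1,z_2,w)$ given by Lemma \ref{star}, and write $[p,q]$ for the product of $\R^{d-2}$ with the plane sector between $p$ and $q$. Then $\St_{K'}(v)=[a,b]$. The set $\St_K(b)$ has the form $\{z_2\geq\psi(z_1,w)\}$, where $\psi$ is Lipschitz and vanishes for $z_1\geq0$. So $[v,b']\subset\St_{K'}(b)$ for $b'=(-1,m)$ and $m$ large. Choose $c_1\in T\times\id$ supported in $[v,b']$ and sending $b$ to $v+b$. Choose $c_2\in T\times\id$ supported in $[a,b]$ and sending $v+b$ to $v$. Both belong to $\Lambda_{K'}$. The product $c=c_2c_1$ maps $[a,b]$ onto $[a,v]$ and fixes all maximal cones of $K$ not containing $b$. This proves the claim.

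Let $f\in P_d$. By (F2) and the claim, $f$ is linear on the cones of a unimodular fan $K$ with $\Lambda_{K_0}\subset\Lambda_K$. On the star of any ray $p$ it agrees with an element of $Q_d$. Indeed, up to matrices we have $p=f(p)=e_d$, and then $f(y,t)=(g(y),t+\phi(y))$ on the star, with $g\in P_{d-1}$ and $\phi$ integral. Consequently $f\Lambda_Kf^{-1}\subset Q_d$. As $\mu\in\Lambda_{K_0}$, the group $Q_d$ contains the normal closure of $\mu$, and Proposition \ref{normal} applies.
\end{proof}

\subsection{Some commutators in $G_d$}

A \emph{rescaling} is a map which is linear on the cones of a simplicial fan and multiplies each ray by a positive number.

\begin{lemma}\label{small}
The group $[G_d,G_d]$ contains all shears, all rescalings, $GL_d^+(\R)$, and every $f\in G_d$ with $\Lip(f-\id)<1$.
\end{lemma}

\begin{proof}
A shear is conjugate to its square by $(y,t)\mapsto(y,2t)$. Let $r_\lambda$ multiply $t$ by $\lambda$ on $\{t\geq0\}$ and be the identity elsewhere. By Lemma \ref{star}, rescaling one ray by $\lambda$ is conjugate to $r_\lambda$. So $[\lambda\,\id]=m[r_\lambda]$ whenever there is a simplicial fan with $m$ rays. Taking $m=d+1$ and $m=d+2$ gives $[r_\lambda]=0$. This settles rescalings and matrices.

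Suppose that $\Lip(f-\id)<1$. The maps $(f_1,\dots,f_i,x_{i+1},\dots,x_d)$ satisfy the same inequality, so they belong to $G_d$. Hence $f$ is a product of elements which change only one coordinate. Let $(y,t)\mapsto(y,\Phi(y,t))$ be such an element. The function $\Phi$ is linear on the chambers of a hyperplane arrangement. Sorting the non-vertical hyperplanes above each $y$ gives piecewise linear functions $\phi_0\leq\dots\leq\phi_m$ such that $\Phi(y,\cdot)$ breaks only at the points $\phi_i(y)$. By inserting more functions, we arrange that each $\phi_i-\phi_{i-1}$ is a positive multiple of a hat function.

The slope of $\Phi(y,\cdot)$ between $\phi_{i-1}(y)$ and $\phi_i(y)$ is continuous on the connected set $\{\phi_{i-1}<\phi_i\}$. It takes finitely many values, so it is constant. The same holds below $\phi_0$ and above $\phi_m$. Composing with conjugates of the $r_\lambda$ by shears makes all these slopes equal. What remains is the product of a shear and a matrix.
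\end{proof}

\section{The complex of flips}

The purpose of this section is to prove the following.

\begin{theorem}\label{compare}
The inclusion $P_d\subset G_d$ induces an isomorphism $H_1(P_d)\to H_1(G_d)$.
\end{theorem}

\subsection{The integral lift of a flip}

For a simplicial complex $K$ with vertices in a finite set $I$, put $|K|=\bigcup_{\sigma\in K}\R_{\geq0}^\sigma\subset\R^I$. A homeomorphism between such cones is \emph{integral} if both it and its inverse are given by integer matrices on finitely many rational polyhedral cones. We regard a simplicial fan as a complex on its set of rays. A choice of generators gives a homeomorphism $\pi_K:|K|\to\R^d$. It is integral if $K$ is unimodular and the generators are primitive.

For disjoint nonempty sets $A,B\subset I$, with indicator vectors $\one_A,\one_B$, put
\[\varphi_{A,B}(y)=y-\big(\min_{a\in A}y_a\big)(\one_A-\one_B).\]
Suppose that $B\notin K$ and that the link of $A$ is $\partial B*L$. The \emph{flip} $K'$ of $K$ is obtained by replacing $A*\partial B*L$ with $\partial A*B*L$. Then $\varphi_{A,B}:|K|\to|K'|$ is an integral homeomorphism, with inverse $\varphi_{B,A}$. When $B$ is a single vertex, the flip is the stellar subdivision of $A$.

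By Alexander's theorem (\cite{Al}), PL homeomorphic complexes are related by stellar subdivisions and their inverses. Their cones are therefore integrally homeomorphic. In particular, if $K$ is a PL $(d-1)$-sphere there is an integral homeomorphism $|K|\to\R^d$.

\begin{definition}
An integral homeomorphism of $|K|$ is negligible if such an identification carries it into $[P_d,P_d]$.
\end{definition}

This does not depend on the identification, because $[P_d,P_d]$ is normal in $\PIP(S^{d-1})$.

\begin{lemma}\label{ball}
Let $\tau$ be a nonempty simplex of a PL $(d-1)$-sphere $K$. Every integral homeomorphism $|\St(\tau)|\to\R_{\geq0}^\tau\times\R^{d-\#\tau}$ extends to an integral homeomorphism $|K|\to\R^d$.
\end{lemma}

\begin{proof}
By Newman's theorem (\cite{Hu}), the closed complements of the source and the target are cones on PL balls. Both are thus integrally homeomorphic to $\R_{\geq0}\times\R^{d-1}$. An integral homeomorphism of the boundary $\R^{d-1}$ extends as a product.
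\end{proof}

\subsection{Vertices and edges}

Fix nonzero vectors $(a_i)_{i\in I}$ which span $\R^d$ positively, and let $\pi:\R^I\to\R^d$ send $e_i$ to $a_i$. A \emph{weight} is a point $\omega$ of $\Omega=\R_{>0}^I$. A \emph{face} of $\omega$ is a set $J=\{i:\ell(a_i)=\omega_i\}$, where $\ell$ is a linear form with $\ell(a_i)\leq\omega_i$ for all $i$.

We recall some standard facts (\cite[Chapter 7]{GKZ}, \cite[Chapters 2 and 5]{DRS}). The faces of $\omega$ span a regular fan, and every regular fan with rays among the $a_i$ arises in this way. The weights with given faces form a convex set. If $\omega'$ is close to $\omega$, its faces are obtained by taking in each face of $\omega$ the regular subdivision with heights $\omega'-\omega$.

Put $W_J=\ker\pi\cap\R^J$. For $z\in\ker\pi$, let $z^+$ and $z^-$ be the sets where $z$ is positive and negative. From $\omega\cdot z=\sum z_i(\omega_i-\ell(a_i))$ we read off:
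\begin{equation}\label{sign}
\begin{array}{l}
\text{if }\omega\cdot z>0,\text{ then no face of }\omega\text{ contains }z^+;\\
\text{if }\omega\cdot z=0,\text{ then a face containing }z^+\text{ contains }z^-.
\end{array}
\end{equation}
A \emph{circuit} is a nonzero $z\in\ker\pi$ of minimal support, and its \emph{wall} is $z^\perp\cap\Omega$. For a face $J$ of $\omega$, the space $W_J$ is spanned by circuits orthogonal to $\omega$. So if $\omega$ lies on no wall, its faces form a simplicial sphere $K_\omega$.

The vertices of our complex are the chambers cut out by the walls, and its edges are the generic wall crossings. Let us cross from $\omega\cdot z<0$ to $\omega\cdot z>0$, and put $A=z^+$, $B=z^-$. The faces at the wall which contain $A\cup B$ are triangulated first as joins with $A*\partial B$, and then as joins with $\partial A*B$. By (\ref{sign}), the other faces are simplices containing neither $A$ nor $B$. Thus $\varphi_{A,B}$ maps the old cone to the new one. It is either the lift of a flip or the identity. Composing these maps defines the \emph{holonomy} of a generic path in $\Omega$.

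\subsection{2-cells}

\begin{proposition}\label{loops}
The holonomy of every generic loop in $\Omega$ is negligible.
\end{proposition}

Since $\Omega$ is convex, it suffices to treat a small loop around a generic point $\omega$ of a codimension two intersection of walls. These loops are the $2$-cells. The circuits orthogonal to $\omega$ span a plane $W$, whose support we denote by $J_0$. The $2$-cell is \emph{essential} if some face of $\omega$ contains $J_0$. The first lemma disposes of the other ones, which express that flips commute.

\begin{lemma}\label{commute}
Let $\omega$ be any weight such that $\dim W_J\leq1$ for all its faces $J$. Then every generic loop close to $\omega$ has trivial holonomy.
\end{lemma}

\begin{proof}
By (\ref{sign}), each map $\varphi_{z^+,z^-}$ along the loop preserves $\R_{\geq0}^J$, and is the identity there unless $z\in W_J$. So only one wall matters for $J$, and it is crossed alternately in the two directions.
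\end{proof}

Call an essential $2$-cell \emph{standard} if $W$ contains a vector $x-e_v$, where $x\geq0$ has support $J_0\setminus\{v\}$.

\begin{lemma}\label{standard}
The holonomy of a standard $2$-cell is negligible.
\end{lemma}

\begin{proof}
Choose $0\neq z\in W$ with $z_v=0$. Write $J_0=\{v\}\sqcup A\sqcup B\sqcup C$, where $A=z^+$ and $B=z^-$. Both are nonempty, since $\omega\cdot z=0$. Up to scalars, the circuits in $W$ are $z$ and the vectors $x-tz-e_v$ with $t=x_i/z_i$ and $i\in A\cup B$. As $\omega'$ runs along the loop, the point $(p,q)=(\omega'\cdot z,\ \omega'\cdot(x-e_v))$ turns once around the origin.

Consider the half of the loop where $p>0$, with $q/p$ increasing. Let $t_1<\dots<t_r$ be the values of $x_a/z_a$ on $A$, taken on the subsets $A_1,\dots,A_r$. While $q<t_1p$, neither $v$ nor $A$ is a simplex, by (\ref{sign}). Hence the walls with $t<0$ act trivially, and the complex is a constant $K$. Each face $J\supset J_0$ of $\omega$ is triangulated in $K$ as the join of $\partial A$ with the simplex $J\setminus(A\cup v)$.

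Put $\tau_i=A_{>i}\cup B\cup C$. Crossing $q=t_ip$ gives the map $\varphi_i=\varphi_{\tau_i,\,v\cup A_{<i}}$. Let $b_i=\varphi_{\tau_i,v}$ be the stellar subdivision of $K$ at $\tau_i$, and let $m_i(y)=\min_{\tau_i}y$. Then $\varphi_1=b_1$. For $i\geq2$ the minimum of $b_{i-1}(y)$ on $\tau_i$ is $m_i(y)-m_{i-1}(y)$, and substitution gives
\[\varphi_i\,b_{i-1}=b_i\,s_i,\qquad s_i(y)=y+m_i(y)\one_{A_{<i}}-m_{i-1}(y)\one_{A_{\leq i}}.\]

We claim that $s_i$ is a negligible homeomorphism of $|K|$. It is the identity where $m_i=0$. By (\ref{sign}), a face of $\omega$ containing $\tau_i$ contains $J_0$. Therefore
\[|\St(\tau_i)|=\R_{\geq0}^{\tau_i}\times|\partial A_{\leq i}|\times|L|\]
for some PL sphere $L$, possibly empty. On this star $\min_{A_{\leq i}}y=0$. It follows that $m_{i-1}(y)$ is the minimum of $y+m_i(y)\one_{A_{<i}}$ on $A_{\leq i}$. Identify $|\partial A_{\leq i}|$ with $\R^{A_{\leq i}}/\R\one_{A_{\leq i}}$ by projection, identify $|L|$ integrally with a vector space, and extend by Lemma \ref{ball}. Then $s_i$ becomes the integral shear by $\max(0,m_i)$ in the direction of $\one_{A_{<i}}$. Lemma \ref{E} gives the claim.

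So this half of the loop has holonomy $\varphi_{B\cup C,v}\,s$, with $s$ negligible. Likewise the half $p<0$, run from $q<0$ to $q>0$, has holonomy $\varphi_{A\cup C,v}\,s'$, with $s'$ negligible. At both ends, the passage from the first half to the second is $\varphi_{B,A}$. It remains to check that on $|K|$
\[\varphi_{B,A}\,\varphi_{B\cup C,v}=\varphi_{A\cup C,v}\,\varphi_{B,A}.\]
As $\min_Ay=0$, both sides send $y$ to
\[y-(\min\nolimits_By)(\one_B-\one_A)-(\min\nolimits_{B\cup C}y)(\one_{A\cup C}-e_v).\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{loops}]
We cut an essential $2$-cell $\gamma$ into standard ones by adding a vector. Give $W$ a Euclidean norm. Let $c_i\in W^*$ be the $i$-th coordinate form, and put $x_i=\|c_i\|$, so that $x$ has support $J_0$. Adjoin the vector $a_v=\pi(x)$, which is nonzero because $J_0$ lies in a face. Put $t_0=\omega\cdot x$. The faces of $(\omega,t_0)$ are those of $\omega$, with $v$ added to the ones containing $J_0$. Hence every face $J$ of a nearby weight satisfies
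\[W_J\subset W'=W\oplus\R(x-e_v).\]
Consider the cylinder $\gamma\times[t_0-\delta,t_0+\delta]$, with $\delta$ small and $\gamma$ much smaller, and perturb it into general position.

At the top $v$ belongs to no face, so the holonomy is that of $\gamma$. A face $J$ of $(\omega,t_0-\delta)$ has $W_J\subset W$, because $W_J$ is orthogonal to this weight. It does not contain $J_0$, by (\ref{sign}). So the holonomy at the bottom is trivial, by Lemma \ref{commute}.

Let $W''$ be the plane of an essential $2$-cell met by the cylinder. It is cut out in $W'$ by the vanishing of one coordinate. It differs from $W$, since $\gamma$ avoids $W^\perp$, so this coordinate is some $i\in J_0$. Let $\xi\in W$ be the unit vector with $c_i(\xi)=-\|c_i\|$, and put $x'=x+\xi$. Then $W''$ is spanned by $x'-e_v$ and $\ker c_i$. We have $x'\geq0$. Moreover $x'_j=0$ only if $c_j$ is a multiple of $c_i$, in which case the $j$-th coordinate vanishes on $W''$. Thus this $2$-cell is standard, and Lemma \ref{standard} ends the proof.
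\end{proof}

\subsection{Proof of Theorem \ref{compare}}

Let $K$ be a regular simplicial fan. Take one vector on each ray of $K$ or $K_0$, and join a weight of $K$ to a weight of $K_0$. The holonomy followed by $\pi_{K_0}$ is an integral homeomorphism
\[\theta_K:|K|\to\R^d.\]
By Proposition \ref{loops} it is well defined modulo $[P_d,P_d]$. We may also use any larger family of vectors, since vectors of large weight belong to no face. Their lengths are irrelevant, since they can be absorbed in the weights. Across a flip $\varphi:|K|\to|K'|$ we have $\theta_{K'}\varphi\equiv\theta_K$. This covers stellar subdivisions, which are obtained by lowering the weight of a new vector. There are two consequences.

\begin{itemize}
\item[(a)] \emph{For any choice of generators, $\pi_K\theta_K^{-1}\in[G_d,G_d]$.} The choice does not matter, by Lemma \ref{small}. At a flip, choose the generators so that the circuit is $\one_A-\one_B$. Then $\pi_{K'}\varphi=\pi_K$, so the assertion propagates from $K_0$.
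\item[(b)] \emph{If $K$ is unimodular, with primitive generators, then $\pi_K\theta_K^{-1}\in[P_d,P_d]$.} Indeed $\pi_{K'}\varphi=\pi_K$ for a blow-up, and (F3) applies.
\end{itemize}

Say that a simplicial fan $K$ is \emph{adapted} to $f\in G_d$ if $f$ is linear on its cones and both $K$ and $fK$ are regular.

\begin{lemma}\label{adapt}
Any fan $L$ has a refinement adapted to finitely many given elements $f_j\in G_d$. It can be taken unimodular if $L$ is rational and all $f_j\in P_d$.
\end{lemma}

\begin{proof}
Include the identity among the $f_j$, and assume that they are all linear on the cones of $L$. Let $\psi_j=\sum|\ell|$, where $\ell$ runs over equations of the hyperplanes spanned by the codimension one cones of $f_jL$. The function $\psi=\sum_j\psi_jf_j$ is convex on each cone of $L$, and its domains of linearity there form a fan $L'$. For $m$ large, $m\psi_j+\psi f_j^{-1}$ is strictly convex on $f_jL'$. Now apply (F1) to $L'$.
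\end{proof}

For $K$ adapted to $f$, let $f_*:|K|\to|fK|$ be the relabelling of the vertices, and put
\[\rho(f)=[\theta_{fK}\,f_*\,\theta_K^{-1}]\in H_1(P_d).\]
The map in brackets preserves orientation, by (a).

To see that $\rho(f)$ does not depend on $K$, it suffices by Lemma \ref{adapt} to compare $K$ with an adapted refinement $K'$. Let $(a_i)$ generate the rays of $K'$. Let $\psi$ and $\psi'$ be positive strictly convex functions on $K$ and $fK$. Choose a path $\eta(t)$ in $\R^I$ which starts at the indicator vector of the new rays and ends at the values of a strictly convex function on $K'$. For $m$ large, consider the weights
\[m\psi(a_i)+\eta_i(t)\ \text{ on }(a_i),\qquad m\psi'(fa_i)+\eta_i(t)\ \text{ on }(fa_i).\]
They have the same faces, namely those of the subdivisions of the cones of $K$ with heights $\eta(t)$. After perturbing $\eta$, we get generic paths from $K$ to $K'$ and from $fK$ to $fK'$ with the same holonomy. This proves independence.

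By Lemma \ref{adapt} again, $\rho$ is a homomorphism on $G_d$. We have $f=\pi_{fK}f_*\pi_K^{-1}$ for corresponding generators. So (b) shows that $\rho$ induces a left inverse of $H_1(P_d)\to H_1(G_d)$, and (a) shows that it induces a right inverse. \qed

\section{The abelianization $H_1(G_d)$}

\begin{theorem}\label{real}
We have $H_1(G_d)\cong\Pi$ for $d=5,6$, and $H_1(G_d)=0$ for all other $d\geq2$.
\end{theorem}

Let $\D_k$ be the group of homogeneous orientation-preserving homeomorphisms of $\R^k$ which are diffeomorphisms away from $0$. It deformation retracts onto $\Diff^+(S^{k-1})$. We use the following theorems.
\begin{itemize}
\item[(D1)] The inclusion $GL_k^+(\R)\to\D_k$ is a homotopy equivalence for $k\leq4$ (\cite{Sm1,Ha}).
\item[(D2)] The group of pseudo-isotopies of $S^m$ is connected for $m\geq5$ (\cite{Ce}).
\item[(D3)] Every element of $\Diff^+(S^4)$ or $\Diff^+(S^5)$ is pseudo-isotopic to the identity (\cite{KM,Sm2}). With (D2), this shows that $\D_6$ is connected.
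\end{itemize}

\subsection{Conical maps}

Take the closure of the space of homogeneous piecewise linear maps $\R^d\to\R^d$ in the Lipschitz norm. The orientation-preserving bi-Lipschitz homeomorphisms in it form an open set $\U_d$. If piecewise linear maps $f,f'$ are at distance less than $1/(3\Lip(F^{-1}))$ from $F\in\U_d$, then they belong to $G_d$ and $\Lip(f'f^{-1}-\id)<1$. By Lemma \ref{small}, the formula $[F]=[f]$ defines a locally constant map $\U_d\to H_1(G_d)$. It satisfies $[LFg]=[F]+[g]$ for $L\in GL_d^+(\R)$ and $g\in G_d$.

Let $X$ be a subcomplex of a simplicial fan. Near a cone $\sigma$ we use coordinates $(z,w)\in\langle\sigma\rangle\oplus\sigma^\perp$. The relative interior of $\sigma$ is $\sigma^\circ$.

\begin{definition}
A homogeneous orientation-preserving homeomorphism $F$ of $\R^d$ is conical along $X$ if it is a local diffeomorphism off $X$ and, for each $\sigma\in X$, it has the form $F(z,w)=Mz+\gamma(w)$ near $\sigma^\circ$, with $M$ linear and $\gamma$ homogeneous.
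\end{definition}

\begin{lemma}\label{conical}
Let $F$ be conical along $X$.
\begin{enumerate}
\item We have $F\in\U_d$, and the approximating maps can be chosen equal to $F$ on $X$.
\item The map $V\mapsto FV$ is continuous, in the Lipschitz norm, on the set of homogeneous bi-Lipschitz homeomorphisms fixing $X$ pointwise.
\item If $V$ is conical along $X$ and fixes $X$ pointwise, then $FV$ is conical along $X$ and $[FV]=[F]+[V]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We claim that two things hold near each point. First, $DF$, $(DF)^{-1}$ and $\mathrm{dist}(\cdot,X)\,D^2F$ are bounded off $X$. Second, $F$ is a Lipschitz limit of PL maps which agree with it on $X$. Such local approximations can be patched over a compact polyhedron. Indeed, a PL partition of unity gives a piecewise quadratic map, which is the limit of its secant maps on suitable fine subdivisions (\cite{Wh}).

Off $X$ the claim follows from the same theorem on secant maps. At a point $(z,0)\in\sigma^\circ$ we use descending induction on $\dim\sigma$. The claim is known along a small polyhedral sphere in $\{z\}\times\sigma^\perp$. The bounds are invariant under translating $z$ and dilating $w$, and the approximations on the sphere can be coned off. The case $\sigma=\{0\}$ gives the global statement. The bounds show that $F$ and $F^{-1}$ are Lipschitz, which proves 1.

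If $V$ and $V'$ fix $X$ and $\Lip(V'-V)\leq\varepsilon$, then
\[|V'x-Vx|\leq\varepsilon\,\mathrm{dist}(x,X)\leq\varepsilon\,\Lip(V^{-1})\,\mathrm{dist}(Vx,X).\]
So $DF(V'x)-DF(Vx)=O(\varepsilon)$ uniformly off $X$, and the chain rule gives 2. In 3, the local form of $FV$ is immediate. For its class, approximate $V$ by elements of $G_d$ fixing $X$, and apply 2.
\end{proof}

Let $\sigma\in X$ have codimension $k\geq1$, and choose $L\in GL_d^+(\R)$ equal to $F$ on $\sigma$. Near $\sigma^\circ$ we have
\begin{equation}\label{normalform}
L^{-1}F(z,w)=(z+\phi(w),\,g(w)),
\end{equation}
where $g$ is a homogeneous orientation-preserving homeomorphism of $\sigma^\perp\cong\R^k$. We call $g=F_\sigma$ the \emph{normal map}. By changing $L$ we can compose it with any element of $GL_k^+(\R)$. If $\sigma$ is maximal in $X$, then $g\in\D_k$ and $\phi$ is smooth off $0$.

\subsection{Removing a cone}

Let $\C_k$ be the group of compactly supported homeomorphisms $u$ of $\R^k$ which are diffeomorphisms away from $0$ and agree near $0$ with some $g_u\in\D_k$. Suppose that $g_s$ is a smooth path in $\D_k$ with $g_0=\id$. Let $\vartheta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ near $0$ and to $0$ on $[1,\infty)$, with $|r\vartheta'(r)|$ uniformly small. Then
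\begin{equation}\label{slow}
u(w)=g_{\vartheta(|w|)}(w)
\end{equation}
is a proper local diffeomorphism of $\R^k\setminus\{0\}$, equal to the identity near infinity. So $u\in\C_k$ and $g_u=g_1$. Replacing $\vartheta$ by $t\vartheta$ joins $u$ to the identity.

For $u\in\C_k$ and a homogeneous Lipschitz function $\chi\geq0$ on $\R^{d-k}$, put
\[u_\chi(z,w)=\big(z,\ \chi(z)\,u(w/\chi(z))\big),\]
and let $u_\chi$ be the identity where $\chi=0$. When $\chi(z)=\max(0,z)$ on $\R$ we write $\hat u$ for $u_\chi$.

Let $\sigma\neq\{0\}$ be a maximal cone of $X$, with coordinates $\beta_i$ relative to its generators. Let $\chi_\sigma$ be $\varepsilon$ times the average of $\max(0,\min_i\xi_i\beta_i)$, where the $\xi_i$ are independent and have a smooth density supported in $[1,2]$. This function is smooth on $\sigma^\circ$ and comparable there to the distance to $\partial\sigma$. Near the relative interior of a proper face it depends only on the $\beta_i$ vanishing on that face. For small $\varepsilon$ the support of $u_{\chi_\sigma}$ meets $X$ only in $\sigma$. Hence $u_{\chi_\sigma}$ is conical along $X$ and fixes $X$ pointwise.

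The same is true of
\[S_\phi(z,w)=\big(z-\chi_\sigma(z)\,\tilde\phi(w/\chi_\sigma(z)),\ w\big),\]
where $\phi$ is as in (\ref{normalform}) and $\tilde\phi$ is its product with a fixed bump function, supported in the unit ball and equal to $1$ near $0$. It is a homeomorphism because the perturbation has Lipschitz constant $O(\varepsilon)$ in $z$. The path $S_{t\phi}$ shows that $[S_\phi]=0$.

Now suppose that $g_u=g^{-1}$, with $g$ as in (\ref{normalform}). Then $F\,S_\phi\,u_{\chi_\sigma}$ equals $L$ near $\sigma^\circ$, so it is conical along $X\setminus\{\sigma\}$. We say that $\sigma$ has been \emph{removed}. A cone of dimension $d$ can be removed without changing $F$.

\subsection{Generators}

\begin{proposition}\label{onto}
The map $u\mapsto[\hat u]$ is a surjective homomorphism $\C_{d-1}\to H_1(G_d)$.
\end{proposition}

It is a homomorphism by Lemma \ref{conical}. Surjectivity results from the next two lemmas.

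\begin{lemma}
The classes $[u_{\chi_\sigma}]$, with $u\in\C_k$ and $1\leq k\leq d-1$, generate $H_1(G_d)$.
\end{lemma}

\begin{proof}
Let $f\in G_d$ be linear on the cones of a simplicial fan, and let $X$ be obtained by deleting one maximal cone. Then $f$ is conical along $X$, which is the cone on a PL ball. After subdivision, this ball collapses simplicially to a vertex (\cite[Chapter II]{Hu}). So $X$ can be dismantled by deleting pairs $(\sigma,\tau)$, where $\tau$ is a facet of $\sigma$ lying in no other cone. The last pair consists of a ray and $\{0\}$. We show that each pair can be removed from a conical map $F$. Let $k$ be the codimension of $\sigma$. If $k=0$, we use (\ref{slow}) for $\tau$, since $\D_1$ is connected.

Let $k\geq1$. After composing with $S_\phi$ we have $\phi=0$ in (\ref{normalform}). The normal map $F_\tau$, taken with the same $L$, is a homeomorphism of $\R\times\R^k$. It is a diffeomorphism off the ray $\R_{\geq0}\times\{0\}$ and equals $\id\times g$ near the open ray. The induced map of $S^k$ is thus a diffeomorphism off the north pole. By the disc theorem, we can compose it with a diffeomorphism supported away from the pole so that it becomes the identity near the closed southern hemisphere. In the chart $\{1\}\times\R^k$ this is an element of $\C_k$ with germ $g$. We use its inverse to remove $\sigma$.

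Now $\tau$ is maximal, and $F_\tau\in\D_{k+1}$. Let $v\in\C_k$ be the identity near $0$. Composing with $v_{\chi_\sigma}$ keeps $F$ smooth along $\sigma^\circ$ and multiplies $F_\tau$ by a linear conjugate of $\hat v$. Every element of $\Diff^+(S^k)$ is isotopic to one supported in a given ball. So we can make $F_\tau$ isotopic to the identity, and remove $\tau$ by (\ref{slow}). If $\tau=\{0\}$, then $F$ itself is now isotopic to the identity in $\D_d$, so that $[F]=0$. The lemma follows from Lemma \ref{conical}.
\end{proof}

\begin{lemma}
Each $[u_{\chi_\sigma}]$ equals $[\hat v]$ for some $v\in\C_{d-1}$.
\end{lemma}

\begin{proof}
Put $\xi=w/\chi(z)$. The partial derivatives of $\chi\,u(w/\chi)$ are $Du(\xi)$ and $(u(\xi)-Du(\xi)\xi)\otimes d\chi$, and $|\xi|\,|D^2u(\xi)|$ is bounded. So $u_\chi$ changes little in the Lipschitz norm in each of two situations:
\begin{itemize}
\item $u$ is replaced by a Lipschitz-close map supported in a fixed ball;
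\item $\chi$ is replaced by $\chi'$, with $\Lip(\chi'-\chi)\leq\delta$ and $|\chi'-\chi|\leq\delta\chi$ for a small $\delta$.
\end{itemize}
The proof of Lemma \ref{conical} gives PL approximations of $u$. It also gives PL approximations of $\chi_\sigma$ which vanish off $\sigma^\circ$. These satisfy the second condition, because $\chi_\sigma$ is comparable to the distance to $\partial\sigma$.

Two nonnegative homogeneous PL functions with the same positivity set are comparable, so the segment between them gives a path in $\U_d$. Thus, for PL functions $\chi$, the class $[u_\chi]$ depends only on $\{\chi>0\}$. It is unchanged when $\chi$ is composed with an element of $G_{d-k}$, since this conjugates the PL approximations. A simplicial cone is carried to a half-space by such an element. Therefore
\[[u_{\chi_\sigma}]=[\id\times\hat u].\]
The map $f\mapsto\id\times f$ induces homomorphisms $H_1(G_m)\to H_1(G_{m+1})$. By induction it remains to treat the case $d=k+2$.

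Choose homogeneous functions $\chi_1,\chi_2$ of $(s,t)\in\R^2$, smooth where they are positive, as follows. They are positive exactly on $\{|t|<s\}$ and on $\{0<|t|<s\}$ respectively. Both equal $s-|t|$ for $s/2\leq|t|\leq s$. Near the open ray $t=0$, $s>0$, we have $\chi_1=s$ and $\chi_2=|t|$. The maps $u_{\chi_1},u_{\chi_2}$ are conical along the union of the two sectors and fix it pointwise. The argument above and Lemma \ref{conical} give
\[[u_{\chi_1}]=[\id\times\hat u],\qquad[u_{\chi_2}]=2\,[\id\times\hat u].\]
Let $v$ be the restriction of $u_{\chi_1}^{-1}u_{\chi_2}$ to $\{s=1\}$. It is the identity near each point $(t,0)$ with $t\neq0$, because the two factors have the same germ there. It is homogeneous near $(0,0)$. So $v\in\C_{k+1}$, and $[\hat v]=[u_{\chi_2}]-[u_{\chi_1}]=[\id\times\hat u]$.
\end{proof}

\begin{corollary}\label{upper}
We have $H_1(G_d)=0$ for $d\neq5,6$. If $u\in\C_5$ and $g_u$ is isotopic to the identity, then $[\hat u]=0$ in $H_1(G_6)$.
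\end{corollary}

\begin{proof}
Let $u\in\C_{d-1}$. Multiplying $u$ by a map of the form (\ref{slow}) does not change $[\hat u]$. If $g_u$ is isotopic to the identity, we may thus assume that $u$ is the identity near $0$. Then $\hat u\in\D_d$, and $[\hat u]=0$ as soon as $\D_d$ is connected. By (D1) and (D3), this settles $d\leq4$ and the last assertion.

In general we may assume in the same way that $g_u$ preserves the Euclidean norm. In polar coordinates $u$ is then a pseudo-isotopy of $S^{d-2}$, constant near both ends. For $d\geq7$ it is joined to the identity through such maps, by (D2). This gives a path from $\hat u$ to the identity in $\U_d$.
\end{proof}

\subsection{The cases $d=5$ and $d=6$}

\begin{proposition}\label{five}
The map $\Pi=\pi_0\D_5\to\pi_0\U_5$ is bijective. Its inverse defines a map $\nu:\U_5\to\Pi$, which induces an isomorphism $H_1(G_5)\cong\Pi$.
\end{proposition}

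\begin{proof}
Every component of $\U_5$ contains some $f\in G_5$. Remove the nonzero cones of a fan of $f$ in order of decreasing dimension. Their codimensions are at most $4$, so by (D1) we can always use (\ref{slow}). All the correcting maps are then joined to the identity by paths fixing $X$. By Lemma \ref{conical}, $f$ is joined in $\U_5$ to an element of $\D_5$. This proves surjectivity.

Suppose that $\Phi_0,\Phi_1\in\D_5$ are joined in $\U_5$. For any $\eta>0$, polygonal approximation and reparametrization give a path $F_t$ in $G_5$ which is linear on the cones of a fixed fan, is smooth in $t$, and has $\Lip(F_i-\Phi_i)\leq\eta$ for $i=0,1$. We remove the cones for all $t$ at once, keeping $\Lip(F_i-\Phi_i)=O(\eta)$. The implied constants will depend only on $\Phi_0$ and $\Phi_1$, and not on the fan.

Consider a cone $\sigma$ of codimension $k$, where $1\leq k\leq 4$. For $i=0,1$, let $L_i$ be the derivative of $F_i$ at a smooth point very close to some $x\in\sigma^\circ$. All derivatives of the germ (\ref{normalform}) occur arbitrarily near $x$, where $D\Phi_i$ is continuous. Hence $\Lip(\phi_i)$ and $\Lip(g_i^{-1}-\id)$ are $O(\eta)$. Extend $L_0,L_1$ to a smooth family of choices $L_t$. The path $g_t^{-1}$ and the straight segments from $\id$ to $g_0^{-1}$ and to $g_1^{-1}$ form a loop in $\D_k$. By (D1), this loop becomes contractible after changing $L_t$ for $0<t<1$. Formula (\ref{slow}) then gives a smooth family $u_t\in\C_k$ with germs $g_t^{-1}$, in which $u_0$ and $u_1$ come from the straight segments. We remove $\sigma$ with this family.

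If $|r\vartheta'|\leq1$ and $\Lip(\chi_\sigma)\leq1$, the correcting maps at $t=0,1$ are $O(\eta)$-close to the identity. For small $\varepsilon$, the corrections along distinct cones of the same dimension move disjoint sets. So their product is also $O(\eta)$-close to the identity, and the estimate on $F_i-\Phi_i$ persists. After four rounds we have a path in $\D_5$ whose ends are $O(\eta)$-close to $\Phi_0$ and $\Phi_1$. For small $\eta$, straight segments complete it to a path from $\Phi_0$ to $\Phi_1$. This proves injectivity.

If $f,g\in G_5$ are joined to $\Phi,\Psi\in\D_5$, then $fg$ is joined to $\Phi g$. By Lemma \ref{conical} with $X=\{0\}$, the map $\Phi g$ is joined to $\Phi\Psi$. So $\nu$ is a homomorphism on $G_5$, and it is onto. If $\nu(f)=0$, then $f$ is joined to the identity and $[f]=0$.
\end{proof}

Let $d\geq5$, and let $f\in G_d$ be linear on the cones of a simplicial fan $K$. Each cone $\sigma$ of codimension $5$ has a class $\nu(f_\sigma)\in\Pi$. It depends on an orientation of $\sigma^\perp$. Reversing the orientation applies the involution of $\Pi$ given by conjugation with a reflection. Normal maps satisfy the chain rule up to linear maps, so
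\begin{equation}\label{chain}
\nu((fg)_\sigma)=\nu(f_{g\sigma})+\nu(g_\sigma)
\end{equation}
for compatible orientations.

\begin{lemma}\label{refine}
Let $\sigma'$ be a cone of codimension $5$ in a refinement of $K$. If it lies in a cone $\sigma\in K$ of codimension $5$, then $\nu(f_{\sigma'})=\nu(f_\sigma)$. Otherwise $\nu(f_{\sigma'})=0$.
\end{lemma}

\begin{proof}
In the first case the normal maps coincide. In the second, the interior of $\sigma'$ lies in the interior of a cone of $K$ of larger dimension. Up to linear maps, $f_{\sigma'}$ is then the product of a shear and a map $\id\times g$ with $g\in G_4$. The group $G_4$ is perfect, by Corollary \ref{upper}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{real}]
Let $d=6$. The cones of codimension $5$ are rays, so $\sigma^\perp$ is canonically oriented. By (\ref{chain}) and Lemma \ref{refine}, the formula $\partial f=\sum_\sigma\nu(f_\sigma)$ defines a homomorphism $\partial:H_1(G_6)\to\Pi$.

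We claim that $\partial[\hat u]=\nu(g_u)$ for $u\in\C_5$. Let $f\in G_6$ satisfy $\Lip(f-\hat u)<1/(3\Lip(\hat u^{-1}))$. At each $x\neq0$, the one-sided derivatives of $f$ and $\hat u$ differ by a map whose Lipschitz constant obeys the same bound. The segment between them consists of bi-Lipschitz maps $H$ with $H(y+\lambda x)=H(y)+\lambda H(x)$. Passing to the quotients by $x$ and $H(x)$ gives a path in $\U_5$. The derivative of $\hat u$ is linear, except on one ray where it is $\id\times g_u$. The claim follows.

By (D3), every element of $\Pi$ has the form $\nu(g_u)$, so $\partial$ is onto. It is injective by Proposition \ref{onto} and Corollary \ref{upper}.
\end{proof}

\section{Generators for $\PIP^+(S^n)$}

By Theorems \ref{compare} and \ref{real}, the group $P_d$ is perfect for $d\neq5,6$, and $H_1(P_5)\cong H_1(P_6)\cong\Pi$. Together with Proposition \ref{normal} and the simplicity of $T$, this proves Theorem \ref{C}.

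\begin{proof}[Proof of Theorem \ref{A}]
We have $P_2=E_2$. If $P_{d-1}=E_{d-1}$, then $Q_d=E_d$, and Proposition \ref{lower} gives $[P_d,P_d]\subset E_d$. Since $P_3$ and $P_4$ are perfect, we obtain $P_3=E_3$ and then $P_4=E_4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The same argument gives $[P_5,P_5]\subset E_5$. Equality holds because $E_5$ is perfect. This yields the exact sequence, in which the map onto $\Pi$ is $\nu$.

By Proposition \ref{lower}, $P_d$ is generated by $SL_d(\Z)$, by $P_{d-1}\times\id$, and by lifts of generators of $H_1(P_d)$. If $\Pi$ is finitely generated, it follows by induction that every $P_d$ is finitely generated. So is $\PIP(S^{d-1})$, which contains $P_d$ with index two.

Conversely, fix $d\geq5$. For $f\in P_d$, let $\Pi(f)\subset\Pi$ be generated by the classes $\nu(f_\sigma)$, where $\sigma$ runs over the cones of codimension $5$ and both orientations are used. This subgroup is finitely generated. It does not depend on the fan, by Lemma \ref{refine}. By (\ref{chain}),
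\[\Pi(fg)\subset\Pi(f)+\Pi(g),\qquad\Pi(f^{-1})=\Pi(f).\]
For $g\in P_5$ we have $\nu(g)\in\Pi(\id\times g)$, and $\nu(P_5)=\Pi$. So for any generating set $S$ of $P_d$, the subgroups $\Pi(f)$ with $f\in S$ generate $\Pi$. In particular, $\Pi$ is finitely generated if $P_d$ is.

Finally, $\Pi(f)=0$ when $f$ is a matrix. The same holds for $\mu$, whose normal maps along the cones of $K_0$ are linear maps or shears. As $\Pi\neq0$ by \cite{KPT}, we conclude that $E_d\neq P_d$.
\end{proof}

\section{Comments and open questions}

\noindent{\bf High dimensions.}
No new generators appear after dimension five. For $n\geq6$, the proof above shows that $\PIP^+(S^n)$ is generated by $SL_{n+1}(\Z)$ and $P_6\times\id$. Although this group is simple, its elements still record $\Pi$ along their strata of codimension $5$.

\medskip\noindent{\bf Finite presentation.}
Is $\PIP(S^3)$ finitely presented? We have controlled the $2$-cells only modulo commutators, which is not enough for this question. For $n\geq4$ we expect the answer to involve $\pi_1\Diff(S^4)$.

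\medskip\noindent{\bf Birational lifts.}
The shear $\mu$ is the tropicalization of $X_2\mapsto X_2(1+X_1)$. By Theorem \ref{A}, for $d\leq4$ every element of $P_d$ is therefore the tropicalization of a birational map preserving $\bigwedge_i dX_i/X_i$. For $d=2$ this is due to Usnich (\cite{Us}). Does any element of $P_5\setminus E_5$ have such a lift?

\end{document}
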